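# Newton above irregular Hodge in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Newton polygon of an exponential sum on a smooth variety lies above its irregular Hodge polygon, as Deligne hoped. This was known for tori and for curves. The main theorem covers every finite-order character of the fundamental group of the complement of a normal crossing divisor in a smooth proper variety over a finite field. It allows every prime $p$ and needs no lift to characteristic zero. The bound for compactly supported cohomology needs no nondegeneracy hypothesis.

## 1. Introduction

Let $f$ be a regular function on a smooth variety $U$ over $k=\mathbb F_q$, $q=p^a$. The exponential sums of $f$ are governed by the Frobenius eigenvalues on the rigid cohomology of the Dwork isocrystal $\mathcal L_f$. Their valuations, normalized by $\operatorname{ord}q=1$, are the *slopes*. The following general Hodge bounds for them were known.

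* For $f=0$ and $U$ proper, the bound is Katz's conjecture, proved by Mazur and Ogus [M, BO].
* For tori it is due to Adolphson and Sperber [AS1, AS2]. Liu and Wei [LW] treated characters of order $p^m$.
* For open subsets of $\mathbb P^1$ it is Zhu's theorem [Z]. Kramer-Miller [KM1, KM2] treated all curves and abelian characters for $p\ge3$. Kramer-Miller and Upton [KU] determined when equality holds for characters of $p$-power order.

Deligne [De] defined an irregular Hodge filtration on curves and suggested that such filtrations should control slopes. Yu [Y] defined the filtration on $H^i_{\rm dR}(U,d+df)$ in all dimensions, and Esnault, Sabbah and Yu [ESY] proved that its spectral sequence degenerates. To my knowledge, beyond the cases above, Deligne's expectation had been verified only in special families such as those of [FSY]. We prove it in general.

**Theorem A.** *Let $U$ be a smooth quasi-projective variety over a number field and $f\in\mathcal O(U)$. For all but finitely many primes $\mathfrak p$ and all $i$, the Newton polygon of $H^i_{\rm rig}(U_{\mathfrak p},\mathcal L_f)$ lies on or above the irregular Hodge polygon of $H^i_{\rm dR}(U,d+df)$, and their endpoints coincide.*

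This follows from a theorem in characteristic $p$, which we now state.

### Characters

Let $X/k$ be smooth, proper and geometrically connected of dimension $n$. Let $D$ be a strict normal crossing divisor, $U=X\setminus D$, and $P\geq0$ a divisor with support contained in $D$. Fix:

* a class $\xi\in H^1_{\text{ét}}(U,\mathbb Z/p^m)$ and a primitive $p^m$-th root of unity $\zeta$;
* an integer $N\mid q-1$ and $g\in k(X)^\times$ such that $A=\operatorname{div}(g)/N$ is integral on $U$.

These define a $\mu_N\times\mathbb Z/p^m$-torsor $Y\to U$. Its equations are $y^N=g$ and, locally, $Fz-z=f$ for a Witt vector $f=(f_0,\dots,f_{m-1})$. Let $\mathcal L_r$ be the summand of the direct image of the constant isocrystal on which $(y,z)\mapsto(\kappa y,z+l)$ acts by $[\kappa]^{p^r}\zeta^l$. Put $\mathcal L=\mathcal L_0$. After enlarging $k$, every finite-order character of $\pi_1(U)$ arises in this way. The case $m=1$, $g=1$ includes $\mathcal L_f$.

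We say $\xi$ is *bounded by $P$* if, Zariski locally on $X$, one can choose $f$ with $p^{m-1-\nu}\operatorname{div}f_\nu\ge-P$ for all $\nu$. Every $\xi$ is bounded by some $P$. The forms
$$\rho=F^{m-1}df=\sum_\nu f_\nu^{\,p^{m-1-\nu}-1}df_\nu$$
are well defined up to logarithmic forms with poles bounded by $P/p$. So they define a section of $\Omega^1_X(\log D)(P)|_{P_{\rm red}}$, Kato's refined Swan conductor [Ka]. We call $\xi$ *clean* if this section vanishes nowhere. For example, $\mathcal L_f$ is clean if $f$ is a morphism $X\to\mathbb P^1$ whose pole divisor $P$ has multiplicities prime to $p$.

### Hodge slopes

For a $\mathbb Q$-divisor $A$, put $G_w(A)=0$ for $w<0$, $G_0(A)=\mathcal O(\lfloor A\rfloor)$, and
$$G_w(A)=\mathcal O(\lfloor A+wP\rfloor)/\mathcal O(\lfloor A+(w-\epsilon)P\rfloor)\qquad(w>0,\ 0<\epsilon\ll1).$$
Define the $\mathcal O_X$-linear complex
$$\mathcal H^\lambda(A)=\big(\Omega^j_X(\log D)\otimes G_{j-\lambda}(A),\ \rho\wedge\big)_{0\le j\le n}.$$
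For $m=1$ and $A=0$ it is the $\lambda$-th graded piece of Yu's filtration.

Let $\Lambda^i_r$ be the multiset containing $\lambda$ with multiplicity $\dim_k\mathbb H^i(X,\mathcal H^\lambda(p^rA))$. It has finite multiplicities and lies in a discrete subset of $(-\infty,n]$. Write $\operatorname{top}_s$ and $\operatorname{bot}_s$ for the sums of the $s$ largest and the $s$ smallest elements of a multiset.

**Theorem B.** *Suppose $\xi$ is bounded by $P$. Let $\Sigma^i$ be the multiset of slopes of $H^i_{\rm rig}(U,\mathcal L)$, and let $s\le\#\Sigma^i$.*

1. *Each $\Lambda^i_r$ has at least $\#\Sigma^i$ elements, and*
$$\operatorname{top}_s\Sigma^i\le\frac1a\sum_{r=0}^{a-1}\operatorname{top}_s\Lambda^i_r.$$
2. *If $\xi$ is clean, each $\Lambda^i_r$ is finite and contained in $[0,n]$, and*
$$\operatorname{bot}_s\Sigma^i\ge\frac1a\sum_{r=0}^{a-1}\operatorname{bot}_s\Lambda^i_r.$$

If $N\mid p-1$, the multiset $\Lambda^i_r$ does not depend on $r$. Part (2) then says that Newton lies above Hodge, and by (1) the endpoints agree whenever the lengths do. By Poincaré duality, (1) says that the Newton polygon of $H^{2n-i}_c(U,\mathcal L^\vee)$ lies above the polygon with slopes $n-\lambda$, whether or not $\xi$ is clean.

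### Examples

**Curves.** Let $X$ have genus $g_X$, let $A=0$, and let $\xi$ have Swan conductor $d_x>0$ at each geometric point $x$ of $D\ne\emptyset$. Then $\xi$ is clean for $P=\sum d_xx$. We have $\mathcal H^0\simeq\mathcal O(-D)$ and $\mathcal H^1=\Omega^1(\log D)[-1]$. So the Hodge slopes are $0$ and $1$, each $g_X-1+\deg D$ times, together with the $j/d_x$ for $0<j<d_x$. This is the bound of Zhu and Kramer-Miller, now including $p=2$. It is attained in the cases found in [Z, KU].

**Divisibility.** Let $f\in\mathcal O(U)$ be any function with poles bounded by $P$, and let $0<\kappa\le1$. Suppose $\omega_X(D+\lfloor wP\rfloor)$ has no cohomology for $0\le w<\kappa$. Then $\mathcal H^\lambda$ has no cohomology for $\lambda>n-\kappa$. By (1) and the trace formula, $\sum_{x\in U(k)}\zeta_p^{\operatorname{Tr}f(x)}$ is divisible by $q^\kappa$.

**The order of averaging.** Take $q=11^2$, $f=x+1/x$, and a cubic character $\chi$. The twisted sum equals $(q-1)^{-1}\sum_\eta G(\chi\eta)G(\eta)$, where $G$ is the Gauss sum. By Stickelberger's theorem a unique term has least valuation, coming from the exponents $4$ and $44$. The slopes are therefore $2/5,3/5$. Theorem B gives the bound $1/3,2/3$. Averaging the local slopes before ordering them, as in the arXiv version of [KM2, Theorem 1.1], would give $1/2,1/2$, which is too high. The order is immaterial when $N\mid p-1$.

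We do not treat higher rank, or the question of when equality holds.

### Method

Put $b=1/(p-1)$, so that $pb=b+1$. We construct norms on the de Rham–Witt complex of $Y$ which depend on a radius $c$ and on a weight $\theta$ attached to the degree of a form. They are canonical, so they glue without any lift of $X$ or of Frobenius. Frobenius is an isometry from $(pc,1)$ to $(c,0)$. On the open segment from $(b,0)$ to $(pb,1)$, the complex is equivalent to one with a basis given by Hodge cohomology, in which a class of slope $\lambda$ has norm $p^{-\theta\lambda}$.

Weighted Banach spaces of this kind go back to Dwork [Dw]. The de Rham–Witt approach to Katz's conjecture is Nygaard's [N]. The comparison map in §4 follows Davis, Langer and Zink [DLZ]. The Artin–Hasse construction in §3 is used in [KU], and the use of $p$-curvature in §6 is suggested by [OV].

## 2. Norms on de Rham–Witt forms

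Let $N'$ be $N$ times the product of the nonzero multiplicities of $P$. Let $K_1/\mathbb Q_p$ be a finite totally ramified extension containing $\zeta$ and an element of $p$-adic valuation $b/N'$. Let $O$ be its ring of integers and $\mathfrak m$ the maximal ideal. Our coefficient field is $K=W(k)\otimes K_1$, with $|p|=1/p$ and Frobenius acting trivially on $K_1$.

A *chart* is an affine open $X'=\operatorname{Spec}R$ of $X$ with étale coordinates $t_1,\dots,t_n$ such that $D\cap X'=\operatorname{div}(t_1\cdots t_n)$ and each $\operatorname{div}t_l$ is irreducible or empty. Charts cover $X$, and affine opens of charts are charts. Put $U'=U\cap X'$. For a divisor $E$ supported on $D$, let $t^E$ be the monomial in the non-unit coordinates with divisor $E$.

Let $\tilde R$ be the $p$-complete étale lift of $R$ over $W(k)[t]$, and $S$ the $p$-completion of $\tilde R[1/t_1\cdots t_n]$. The Frobenius lift $\varphi(t_l)=t_l^p$ gives maps $\tilde R\to W(R)$ and $S\to W(\mathcal O(U'))$, with $t_l\mapsto[t_l]$. Put $\partial_l=t_l\,\partial/\partial t_l$ and
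$$M=S\otimes\textstyle\bigwedge(d\log t_1,\dots,d\log t_n),\qquad M^{\log}=\tilde R\otimes\bigwedge(d\log t_1,\dots,d\log t_n).$$
Let $F$ act on $M$ by $\varphi$ on coefficients. Let $\iota_l$ be contraction with $\partial_l$.

Let $\alpha$ range over $(\mathbb Z[1/p]\cap[0,1))^n$, and identify $\alpha$ with $\sum\alpha_l\,d\log t_l$. Then
$$W\Omega_{U'}=\Big\{\text{formal sums }\sum_\alpha t^\alpha\omega_\alpha:\ \omega_\alpha\in M,\ \alpha\wedge\omega_\alpha\in M\Big\},\tag{1}$$
with $d(t^\alpha\omega)=t^\alpha(d\omega+\alpha\wedge\omega)$, $F(t^\alpha\omega)=t^{p\alpha}F\omega$ and $V=pF^{-1}$.

This is Deligne's description [I, I.2], and we recall why it holds on a chart. By [BLM, 4.2.3 and 4.4.12], $W\Omega_{U'}$ is the completed saturation of $(M,d,F)$. As $S$ is free over $\varphi(S)$ on the $t^\beta$ with $0\le\beta_l<p$, we have $M[F^{-1}]=\bigoplus t^\alpha M$. So the saturation consists of the finite sums in (1). If $\alpha\neq0$ has denominator $p^\nu$, choose $l$ with $|\alpha_l|=p^\nu$ and put $h=\iota_l(\alpha_l+\partial_l)^{-1}$. Then
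$$dh+hd=1,\qquad h(t^\alpha M)\subset p^\nu t^\alpha M\subset V^\nu M,\tag{2}$$
and likewise for $M^{\log}$. Thus the $\alpha$-term lies in $V^\nu M+dV^\nu M$, and completion replaces the direct sum by the product. It also follows that the canonical map $W\Omega_{U'}\to\Omega_{U'}$ is $\omega\mapsto\omega_0\bmod p$.

Put $\mathcal W=W\Omega_{U'}\otimes K_1$ and $|\omega|=\sup_\alpha|\omega_\alpha|$. For a real divisor $E$ supported on $D$, let $\mathcal W(E)$ consist of those $\omega\in\mathcal W$ for which every $\omega_\alpha$ lies in
$$M_\alpha(E)=t^{-\lfloor E+\operatorname{div}t^\alpha\rfloor}M^{\log}\otimes K_1 .$$

**Lemma 1.** *The norm $|\cdot|$ and the subspaces $\mathcal W(E)$ do not depend on the coordinates. The norm is submultiplicative, and $F$ is a bijective isometry. Moreover $\mathcal W(E)\mathcal W(E')\subset\mathcal W(E+E')$, $F\mathcal W(E)=\mathcal W(pE)$, and*
$$\operatorname{dist}(\omega,\mathcal W(E))=\sup_\alpha\operatorname{dist}(\omega_\alpha,M_\alpha(E))=\sup_{\epsilon>0}\operatorname{dist}(\omega,\mathcal W(E+\epsilon D)).\tag{3}$$

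*Proof.* The formulas show that $F$ is a bijective isometry. Since $dF=pFd$, the unit ball of $W\Omega_{U'}[1/p]$ is the ring $\bigcup_\nu F^{-\nu}W\Omega_{U'}$. This proves the claims about the norm.

The sums in (1) with all $\omega_\alpha\in M^{\log}$ form a differential graded subalgebra. It is closed for the canonical topology and stable under $F$ and $V$, so it contains $W(R)=\sum V^\nu\tilde R$. By (2) it is topologically generated by $W(R)$ and the $d\log[t_l]$. This description is independent of the coordinates, and hence so is $\mathcal W(0)$.

If $E$ has coefficients in $\mathbb Z[1/p]$, then $\mathcal W(E)=F^{-\nu}([t^{-p^\nu E}])\,\mathcal W(0)$ for large $\nu$. In general $\mathcal W(E)$ is the intersection of the $\mathcal W(E')$ over such divisors $E'$ exceeding $E$ on every component. The claims about $\mathcal W(E)$ follow.

Each $t^{-E'}\tilde R\subset S$, with $E'$ integral, has torsion-free $p$-complete quotient. So it is the image of a $W(k)$-linear projection. Applied to coefficients, such projections commute with $\alpha\wedge$ and therefore preserve $\mathcal W$. This gives the first equality in (3). The second holds because, for fixed $\alpha$, $M_\alpha(E+\epsilon D)=M_\alpha(E)$ when $\epsilon$ is small. ∎

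For $c>0$ define
$$|\omega|_c^E=\max\Big(|\omega|,\ \sup_{w\ge0}p^{cw}\operatorname{dist}(\omega,\mathcal W(E+wP))\Big)\in[0,\infty],$$
omitting $E$ when it is $0$. This is independent of the coordinates, increases with $c$, and does not increase on restriction to a smaller chart.

To compute it, split each chain $(M_\alpha(E+wP))_{w\ge0}$ by projections as above. An element of finite norm then has components $\omega_{\alpha,w}$, which we say have *weight* $w$. By (3),
$$|\omega|_c^E=\sup_{\alpha,w}p^{cw}|\omega_{\alpha,w}|.$$
We have
$$|F\omega|_c^{pE}=|\omega|_{pc}^{E},\qquad|\omega\omega'|_c^{E+E'}\le|\omega|_c^E\,|\omega'|_c^{E'}.\tag{4}$$
The equality follows from Lemma 1. For the inequality, cut both factors into slices whose weights lie in intervals of length $\epsilon$, and multiply using Lemma 1. This gives the bound up to a factor $p^{2c\epsilon}$, and we let $\epsilon\to0$.

## 3. Local generators

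Take a chart on which $\xi$ is given by a Witt vector $f$ bounded by $P$. Such vectors form a group, which contains the image of $t^{-\lfloor P/p^{m-1}\rfloor}\tilde R$. Lift $f_0$, subtract, and repeat with $m-1$ in place of $m$. This gives
$$f=\sum_{\mu=1}^mV^{m-\mu}x_\mu,\qquad x_\mu\in t^{-\lfloor P/p^{\mu-1}\rfloor}\tilde R.$$
Since $FdV=d$, the form $\tilde\rho=\sum_\mu F^{\mu-1}dx_\mu\in t^{-P}M^{\log}$ lifts $\rho$.

For $z$ in a torsion-free $p$-complete ring $B$ with a Frobenius lift $\varphi$, Dwork's integrality lemma gives
$$\mathrm{AH}(z,T)=\exp\Big(\sum_{\nu\ge0}\varphi^\nu(z)T^{p^\nu}/p^\nu\Big)\in1+TB[[T]].$$
Define $\gamma_\mu\in\mathfrak m$ by $\mathrm{AH}(1,\gamma_\mu)=\zeta^{p^{m-\mu}}$. Then $\operatorname{ord}_p\gamma_\mu=b/p^{\mu-1}$ and $\sum_\nu\gamma_\mu^{p^\nu}/p^\nu=0$.

Solve $\varphi(z_\mu)-z_\mu=x_\mu$ in the completion of an ind-étale $\mathbb Z_p^m$-torsor over $S$, and put
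$$v=\prod_\mu\mathrm{AH}(z_\mu,\gamma_\mu),\qquad\Phi=\prod_\mu\mathrm{AH}(x_\mu,\gamma_\mu).$$
The Witt vector $z=\sum V^{m-\mu}z_\mu$ solves $Fz-z=f$. Adding $1$ to $z_\mu$ adds $p^{m-\mu}$ to $z$ and multiplies $v$ by $\zeta^{p^{m-\mu}}$. So $v$ lies in $S_Y\otimes O$, where $S_Y$ is the finite étale $S$-algebra lifting $Y$, and it is an eigenvector for $l\mapsto\zeta^l$. Also $v\equiv1\bmod\mathfrak m$ and $\varphi(v)=\Phi v$.

The factor $\mathrm{AH}(x_\mu,\gamma_\mu)$ is a power series over $\tilde R$ in $\gamma_\mu t^{-\lfloor P/p^{\mu-1}\rfloor}$ with constant term $1$. Hence
$$|\Phi-1|_c<1\qquad(c<b).\tag{5}$$

**Lemma 2.** *If $v'$ is built from other coordinates and choices, then $u=v'/v\in W(\mathcal O(U'))\otimes O$ satisfies $|u-1|_c<1$ for all $c<pb$.*

*Proof.* We have $|u-1|<1$ and $Fu=u\Psi$, where $\Psi=\Phi'/\Phi$. By (5), $\kappa=|\Psi-1|_{c/p}<1$. Iterating gives
$$u=F^{-\nu}(u)\,\Psi_\nu,\qquad\Psi_\nu=F^{-1}(\Psi)\cdots F^{-\nu}(\Psi),$$
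and $|\Psi_\nu-1|_c\le\kappa$ by (4).

Truncated Witt vectors have poles of finite order. So for $\epsilon>0$,
$$\operatorname{dist}(F^{-\nu}u,\mathcal W(\epsilon D))=\operatorname{dist}(u,\mathcal W(p^\nu\epsilon D))\longrightarrow0 .$$
Therefore $\operatorname{dist}(u,\mathcal W(wP+\epsilon D))\le\kappa p^{-cw}$ for all $w\ge0$. By (3) the same bound holds with $\epsilon=0$. ∎

Shrink the chart and multiply $y$ by a rational function, so that $y^N=g_0t^{NA'}$ with $g_0\in R^\times$ and $A'$ supported on $D$. Lift $g_0$ to $\tilde g_0\in\tilde R$, and lift $y$ to $\tilde y\in S_Y$ with $\tilde y^N=\tilde g_0t^{NA'}$. Then $\tilde y\in[y]\,W(R)^\times$ and $\varphi(\tilde y)\in\tilde y^p(1+p\tilde R)$. Put
$$e_r=\tilde y^{\,p^r}v,\qquad\eta=d\log e_r=\sum_l\eta_l\,d\log t_l .$$
Substituting $\varphi^\nu z_\mu=z_\mu+x_\mu+\dots+\varphi^{\nu-1}x_\mu$ in the logarithm of $v$ gives
$$\eta=p^r\,d\log\tilde y-\sum_{\mu=1}^m\sum_{\nu\ge0}\pi_{\mu\nu}F^\nu dx_\mu,\qquad\pi_{\mu\nu}=p^\nu\sum_{\kappa\le\nu}\frac{\gamma_\mu^{p^\kappa}}{p^\kappa}=-p^\nu\sum_{\kappa>\nu}\frac{\gamma_\mu^{p^\kappa}}{p^\kappa}.\tag{6}$$

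The valuation of $\gamma_\mu^{p^\kappa}/p^\kappa$ decreases strictly on $\kappa\le\mu-1$ and increases strictly on $\kappa\ge\mu$. Put $w=p^{\nu-\mu+1}$. Then $\pi_{\mu\nu}\in\gamma_\mu^{p^\nu}(1+\mathfrak m)$ for $\nu<\mu$, and $\operatorname{ord}_p\pi_{\mu\nu}=pbw-1$ for $\nu\ge\mu$. Since $F^\nu dx_\mu\in\mathcal W(wP)$,
$$|\pi_{\mu\nu}F^\nu dx_\mu|_c\le\begin{cases}p^{(c-b)w}&\nu<\mu,\\ p^{(c-b)-(pb-c)(w-1)}&\nu\ge\mu.\end{cases}\tag{7}$$
Put $\pi=1-\zeta^{p^{m-1}}$. Then $-\pi_{\mu,\mu-1}\in\pi(1+\mathfrak m)$, so
$$|\eta|_c\le p^{\max(0,c-b)}\quad(c<pb),\qquad|\eta-\pi\tilde\rho|_c<p^{c-b}\quad(b<c<pb).\tag{8}$$

## 4. The global complex

Over a chart, the eigenspace of $W\Omega_Y\otimes K_1$ belonging to $\mathcal L_r$ is $\mathcal We_r$. For $0<c<pb$, $0\le\theta\le1$ and a form $x=\omega e_r$ of degree $j$, put
$$|x|_{c,\theta}=p^{-\theta j}\,|\omega|_c^{\,p^rA'},\qquad\|x\|_{c,\theta}=\max(|x|_{c,\theta},|dx|_{c,\theta}).$$
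By Lemmas 1 and 2, these norms are independent of all choices. They depend only on $r\bmod a$. Let $C_c(X',r)$ be the Banach complex of forms with $\|x\|_{c,\theta}<\infty$. As a topological complex it does not depend on $\theta$.

Frobenius acts by $\varphi=p^jF$ in degree $j$. By (4) and (5), for $c<b$ it is a semilinear isometric isomorphism
$$\varphi:\big(C_{pc}(X',r),\|\cdot\|_{pc,1}\big)\xrightarrow{\ \sim\ }\big(C_c(X',r+1),\|\cdot\|_{c,0}\big).\tag{9}$$

In coordinates, $C_c=C_c^{\rm int}\oplus C_c^{\rm fr}$, where the first summand is the term $\alpha=0$. On the $\alpha$-term, $d$ is the Koszul differential of the commuting operators $\alpha_l+\partial_l+\eta_l$. For $\alpha\ne0$ choose $l$ with $|\alpha_l|\ge p$. By (8), $|\eta_l|_c<p$, so we can put $h=\iota_l(\alpha_l+\partial_l+\eta_l)^{-1}$. On $C^{\rm fr}_c$ this gives
$$dh+hd=1,\qquad h^2=0,\qquad|hx|_{c,\theta}\le p^{\theta-1}|x|_{c,\theta},\qquad\|hx\|_{c,\theta}\le\|x\|_{c,\theta}.\tag{10}$$

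Cover $X$ by finitely many such charts $X_1,X_2,\dots$. On an intersection $X_I$, use the choices made on $X_{\min I}$. Let $\check C_c(r)=\bigoplus_IC_c(X_I,r)$ be the total Čech complex, with the maximum norms.

**Proposition 3.** *There is a Frobenius-equivariant isomorphism $\varinjlim_{c\to0}H^i(\check C_c(r))\cong H^i_{\rm rig}(U,\mathcal L_r)$.*

*Proof.* We use the foundations of rigid cohomology [LS] and two further results.

* Restriction from overconvergent $F$-isocrystals on $(U',X')$ to convergent $F$-isocrystals on $U'$ is fully faithful [Ke, Theorem 5.3].
* Let a log isocrystal on a smooth formal scheme have poles along a relative strict normal crossing divisor $Z$ and be overconvergent along a closed subset. If its exponents lie in $\mathbb Z_{(p)}$ and none is a positive integer, then allowing overconvergent poles along $Z$ does not change its de Rham cohomology [CT, Theorem 1.1.1].

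*Step 1: reduction to $P\ge D$.* On a chart, $\varinjlim C^{\rm int}_c$ is the logarithmic de Rham complex of the module generated by $t^{-\lfloor p^rA'\rfloor}e_r$ over the functions overconvergent along $P$.

This module is a tensor product of two factors. One is generated by $\tilde g_0^{\,p^r/N}v$. It has no poles outside $P$ and has a Frobenius structure, so it is overconvergent by Dwork's trick. The other is the overconvergent log connection of a monomial with exponents in $[0,1)\cap\mathbb Z_{(p)}$.

By [CT] and (10), replacing $P$ by $P+D$ induces a quasi-isomorphism on $\varinjlim C_c(X_I,r)$ for each $I$. So assume $P\ge D$. By full faithfulness, $e_r$ generates the realization of $\mathcal L_r$ on $\operatorname{Spf}\tilde R$, and $\varinjlim C_c^{\rm int}$ is its overconvergent de Rham complex.

*Step 2: the comparison map.* Embed $X_I=\operatorname{Spec}R_I$ diagonally in the product $\mathfrak P_I$ of the formal lifts of its charts, with ideal $J\ni p$. Rigid cohomology is computed by the total complex of the
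$$R\Gamma(]X_I[_{\mathfrak P_I},\,j^\dagger\Omega^\bullet\otimes\mathcal L_r).$$
Restrict to the closed tube $T_I$ of radius $1/p$. It is affinoid, so there $R\Gamma$ is the union over $\nu$ of the sections on $T_I\cap\{|t_1\cdots t_n|^\nu\ge1/p\}$.

The maps $\tilde R\to W(R)$ give a Frobenius-equivariant map $\mathcal O(\mathfrak P_I)\to W(R_I)$, which sends $J$ into $VW(R_I)$. An element $x$ in the image of $J/p$ has $|x|_c\le1$ and $|dx|_c\le p$. The same holds for $p/(t_1\cdots t_n)^\nu$ when $c$ is small. By the Leibniz rule these bounds hold for all products of such elements. So the map extends continuously to the affinoid algebra above, and then to its de Rham complex.

We send the generator $e_r$ from any one chart to the element of the same name. This does not depend on the chart. Indeed, it can be checked on the formal completion of $\mathfrak P_I$ along $U\cap X_I$. There $Y$ lifts uniquely, and the map to Witt vectors extends uniquely to that lift, compatibly with all the maps $S_Y\to W(\mathcal O_Y)$.

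We obtain maps to $\varinjlim C_c(X_I,r)$ which are functorial in $I$ and commute with Frobenius.

*Step 3.* Pullback along the projection from $\mathfrak P_I$ to its first factor is a quasi-isomorphism, since rigid cohomology is independent of the frame. Its composite with our map is the inclusion of $\varinjlim C_c^{\rm int}$, which is a quasi-isomorphism by (10). So our map is a quasi-isomorphism for each $I$, and hence on total complexes. ∎

Fix $i$ and put $H_r=H^i_{\rm rig}(U,\mathcal L_r)$. It is a summand of $H^i_{\rm rig}(Y)$, so it is finite-dimensional [B]. For $x\in H_r$, let $\|x\|_{c,\theta}$ be the infimum of the norms of the cocycles of $\check C_c(r)$ that represent $x$.

**Lemma 4.** *This is a norm on $H_r$, and $\|\varphi x\|_{c,0}=\|x\|_{pc,1}$ for $c<b$.*

*Proof.* The map $H^i(\check C_c(r))\to H_r$ is onto for small $c$, and hence for all $c<pb$ by (9). So the infimum is finite. The equality also follows from (9).

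Let $Z$ be the Banach space of cocycles. It remains to show that the kernel of $Z\to H_r$ is closed. This kernel is the union of the images of the Banach spaces
$$Z_\nu=\{(z,y)\in Z\times\check C_{c/\nu}(r):\ z\text{ is the coboundary of }y\},\qquad\nu\ge1.$$
It has a finite-dimensional complement $Z'$. By Baire's theorem and the open mapping theorem, some $Z_\nu\oplus Z'\to Z$ is onto and open. So the projection $Z\to Z'$ is continuous, and its kernel is closed. ∎

## 5. The Hodge model

**Proposition 5.** *There are Banach complexes $\mathbf H_\theta$, $0<\theta<1$, with the following properties.*

1. *$\mathbf H^i_\theta$ consists of the families $(x_\lambda)$ in $K$, indexed by the multiset $\Lambda^i_r$, for which the norm $\sup p^{-\theta\lambda}|x_\lambda|$ is finite.*
2. *There are mutually inverse homotopy equivalences of norm at most $1$ between $\mathbf H_\theta$ and $(\check C_{b+\theta}(r),\|\cdot\|_{b+\theta,\theta})$.*
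3. *The differentials and the equivalences commute with the inclusions as $\theta$ decreases.*

*Proof.* We use the perturbation lemma [C] twice, in the following form. Let a Banach complex $(C,d)$ be the orthogonal sum of a subcomplex $C'$ and a subcomplex with a contraction $h$, where $h^2=0$ and $\|h\|\le1$. Extend $h$ by zero, and let $\Pi$ be the projection to $C'$. Let $d+\delta$ be another differential, with $\|\delta\|\le1$ and with $h\delta$ nilpotent or of norm less than $1$. Then
$$d+\Pi\delta(1+h\delta)^{-1}$$
is a differential on $C'$. The maps $(1+h\delta)^{-1}$ and $\Pi(1+\delta h)^{-1}$ are mutually inverse homotopy equivalences with $(C,d+\delta)$, and they have norm at most $1$.

*Removing the fractional parts.* Take $\delta$ to be the Čech differential and $h$ as in (10). Then $h\delta$ is nilpotent. We get a differential $d_1$ on $Z=\bigoplus_IC^{\rm int}_{b+\theta}(X_I,r)$, given by a formula independent of $\theta$.

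By (8), the norms $\|\cdot\|_{b+\theta,\theta}$ and $|\cdot|_{b+\theta,\theta}$ agree on $Z$. Both $\delta$ and $\Pi$ have norm at most $1$ for the latter norm. So by (10), $d_1$ has norm at most $1$, and
$$d_1=d+\Pi\delta+(\text{an operator of norm}\le p^{\theta-1}).\tag{11}$$

*Grading.* The weights in $Z$ lie in $\frac1{N'}\mathbb Z$. For each such $w\geq0$ choose $\varpi_w\in K_1$ of valuation $bw$, with $\varpi_{w+1}=\pi\varpi_w$. Let $Z_\lambda$ be the sum of the pieces of form degree $j$ and weight $w$ with $j-w=\lambda$. Give it the norm whose unit ball is generated by the elements $\varpi_w\omega e_r$ with $|\omega|\le1$.

The $(b+\theta,\theta)$-norm on $Z_\lambda$ is $p^{-\theta\lambda}$ times this norm, because
$$p^{-\theta j}\,p^{-bw}\,p^{(b+\theta)w}=p^{-\theta\lambda}.$$
The space $Z$ consists of the bounded sums of elements of the $Z_\lambda$. These sums converge for every smaller $\theta$, so $d_1$ is determined by its blocks $Z_\lambda\to Z_{\lambda'}$.

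The norm of a block is a constant times $p^{\theta(\lambda-\lambda')}$, and it is at most $1$ for every $\theta\in(0,1)$. It is therefore at most
$$p^{-\min(\theta,1-\theta)\,|\lambda-\lambda'|}.\tag{12}$$

*The diagonal blocks.* Since each $X_I$ is affine, the reduction modulo $\mathfrak m$ of the unit ball of $Z_\lambda$ is the space of Čech cochains of $\mathcal H^\lambda(p^rA)$. We claim that the diagonal block reduces to the total Čech differential. By (11), it suffices to examine $d$ and $\Pi\delta$ modulo terms of smaller norm.

Differentiation of coefficients has norm at most $p^{-\theta}$. So by (8), $d$ sends $\varpi_w\omega e_r$ to $\varpi_{w+1}\tilde\rho\wedge\omega e_r$ plus smaller terms.

For $\Pi\delta$, take an element $\varpi_w\omega e'_r$, with $\omega$ an integral form of weight $w$ in the coordinates of another chart. By Lemma 2 we may replace $e_r'$ by $(\tilde y'/\tilde y)^{p^r}e_r$. The form $\omega(\tilde y'/\tilde y)^{p^r}$ lies in $W\Omega\cap\mathcal W(p^rA'+wP)$. Modulo $p$, its term $\alpha=0$ is its image in $\Omega_{U\cap X_I}$. So $\Pi\delta$ reduces to the usual Čech differential, which proves the claim.

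*Removing the acyclic part.* Choose a basis of each reduced complex consisting of representatives of a basis of its cohomology and of pairs (a cochain, its coboundary). As $K$ is discretely valued, this lifts to an orthonormal basis of $Z_\lambda$. Let $d_0$ send the first member of each lifted pair to the second and kill the other basis vectors.

By the claim and (12), $\|d_1-d_0\|<1$ for each $\theta$. Apply the perturbation lemma to $(Z,d_0)$ with $\delta=d_1-d_0$. This gives $\mathbf H_\theta$. No formula depends on $\theta$, which proves (3). ∎

## 6. Crossing the radius $b$

This section is needed only for Theorem B(2). For small $\epsilon>0$, write $x\lesssim y$ if $x\le p^{C\epsilon}y$ with $C$ independent of $\epsilon$.

Assume $\xi$ is clean. We can then choose the cover so that each chart either misses $P$, or has an index $l$ for which the coefficient of $d\log t_l$ in $t^P\rho$ is a unit.

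**Proposition 6.** *For $x\in H_r$ we have $\|x\|_{b+\epsilon,\epsilon}\lesssim\|x\|_{b-\epsilon,\epsilon}$.*

*Proof.* Take a chart of the second kind. Let $B_\pm$ be the degree zero part of $C^{\rm int}_{b\pm\epsilon}$, with norm $|\cdot|_\pm$. Put $\partial=\partial_l$ and $\nabla=\partial+\eta_l$. We first prove two statements.

(i) Every $u\in B_-$ equals $y+\nabla z$ with $|y|_+,|z|_-\lesssim|u|_-$.

(ii) If $z\in B_-$ and $\nabla z\in B_+$, then $z\in B_+$ and $|z|_+\lesssim\max(|z|_-,|\nabla z|_+)$.

The operator $\nabla$ has norm $\lesssim1$ on both spaces. So it suffices to prove (i) and (ii) for $\Theta=\nabla^p-\nabla$.

Call an operator *negligible* if its norm on both spaces is $\lesssim|\varpi|$, where $\varpi$ is a uniformizer of $K$. Let $\tau$ be the coefficient of $d\log t_l$ in $\pi\tilde\rho$. It is $\pi t^{-P}$ times a unit of $\tilde R$. We claim that $\Theta-\tau^p$ is negligible.

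By Jacobson's formula and the congruence $\partial^p\equiv\partial\bmod p$, modulo negligible operators we have
$$\Theta\equiv\eta_l^p+\partial^{p-1}(\eta_l)-\eta_l,$$
and this expression is additive in the terms of (6). It vanishes modulo $p$ on the term $p^rd\log\tilde y$, which is a logarithmic derivative. By (7), the terms with $\nu\ge\mu$ are negligible. The others may be replaced by $-a_{\mu\nu}$, where $a_{\mu\nu}=\gamma_\mu^{p^\nu}\varphi^\nu(\partial x_\mu)$. Now
$$a_{\mu\nu}^p\equiv a_{\mu,\nu+1},\qquad\partial^{p-1}a_{\mu0}\equiv a_{\mu0},\qquad\partial a_{\mu\nu}\equiv0\quad(\nu\ge1).$$
The sum therefore telescopes to $-\sum_\mu a_{\mu,\mu-1}^p\equiv\tau^p$, proving the claim.

Let $T$ be the projection onto weights at most $p$. Put $Q=\tau^{-p}(1-T)$ and $T'=\tau^{-p}T\tau^p$. The operator $Q$ lowers weights by $p$ and divides by $\pi^p$, so it has norm $\lesssim1$ on $B_\pm$. The operators $T$ and $T'$ have images of bounded weight, and they map $B_-$ to $B_+$ with norm $\lesssim1$. By the claim,
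$$\Theta Q+T=1+\text{negligible},\qquad Q\Theta+T'=1+\text{negligible}.$$
For small $\epsilon$, both right sides are isometric automorphisms of $B_+$ and of $B_-$. The first identity gives (i), and the second gives (ii). On a chart missing $P$ we have $B_+=B_-$, and both statements are trivial.

Call a normed complex *well exact* if each cocycle $z$ is the coboundary of some $y$ with $\|y\|\lesssim\|z\|$. Statements (i) and (ii) say that the total complex
$$B_+\to B_+\oplus B_-\to B_-$$
of $\nabla$ and the inclusion is well exact.

Consider the cone of $\check C_{b+\epsilon}(r)\to\check C_{b-\epsilon}(r)$, with $\theta=\epsilon$. Filter it by Čech degree. The fractional parts of the graded pieces are well exact by (10). Filter the integral parts by their degree in the $d\log t_{l'}$, $l'\neq l$. The resulting pieces are copies of the three-term complex above, with norms changed by factors $p^{O(\epsilon)}$.

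The number of steps is independent of $\epsilon$, and all differentials have norm $\lesssim1$. Correcting a cocycle one step at a time shows that the cone is well exact. So every cocycle $z$ of $\check C_{b-\epsilon}(r)$ is cohomologous to a cocycle of $\check C_{b+\epsilon}(r)$ of norm $\lesssim\|z\|$. ∎

## 7. Proofs of the theorems

**Proof of Theorem B.** A norm on a finite-dimensional $K$-space has an orthogonal basis. It induces norms on exterior powers, for which wedge products of that basis are orthogonal. Maps of norm at most $1$ induce maps of norm at most $1$. Abbreviate $\|\cdot\|_{b+\theta,\theta}$ to $\|\cdot\|_\theta$.

We claim that for $0<\theta<\theta'<1$ and $x\in\bigwedge^sH_r$,
$$\|x\|_\theta\le p^{(\theta'-\theta)\operatorname{top}_s\Lambda^i_r}\,\|x\|_{\theta'}.\tag{13}$$
By Proposition 5, $\|\cdot\|_\theta$ on $H_r$ is the quotient norm from the cocycles of $\mathbf H^i_\theta$. In particular $\dim H_r\le\#\Lambda^i_r$, and $\dim H_r=\dim H_0$ by (9).

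Lift a $\theta'$-orthogonal basis of $H_r$ to cocycles of $\mathbf H^i_{\theta'}$ of almost the same norms. The $\theta$-norm of a wedge of $s$ of these cocycles is the supremum of
$$p^{-\theta(\lambda_1+\dots+\lambda_s)}\,\big|\text{the minor with rows }\lambda_1,\dots,\lambda_s\big|.$$
Passing from $\theta'$ to $\theta$ multiplies this by at most the factor in (13). This proves (13).

Take $\theta=\epsilon$ and $\theta'=1-p\epsilon$, so that $b+\theta'=p(b-\epsilon)$. Write $\|\cdot\|$ for $\|\cdot\|_{b-\epsilon,0}$. Changing the second parameter of a norm by $O(\epsilon)$ changes it by a factor $p^{O(\epsilon)}$. So monotonicity in $c$ and Lemma 4 give
$$\|x\|\lesssim\|x\|_\theta,\qquad\|\varphi x\|\lesssim\|x\|_{\theta'}\lesssim\|\varphi x\|.$$
With (13), this yields $\|x\|\lesssim p^{\operatorname{top}_s\Lambda^i_r}\|\varphi x\|$.

Compose these inequalities for $r=0,\dots,a-1$. The linear operator $\varphi^{-a}$ on $\bigwedge^sH_0$ then has norm $\lesssim p^{\sum_r\operatorname{top}_s\Lambda^i_r}$. Its spectral radius is $q^{\operatorname{top}_s\Sigma^i}$. Letting $\epsilon\to0$ proves (1).

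Now let $\xi$ be clean. For $\lambda<0$, the complex $\mathcal H^\lambda$ is the tensor product of $G_{-\lambda}$ with the Koszul complex of the nowhere vanishing section $\rho$ on $P_{\rm red}$. It is therefore acyclic. So $\Lambda^i_r$ is finite and contained in $[0,n]$, and the underlying complex of $\mathbf H_\theta$ does not depend on $\theta$.

We may thus exchange $\theta$ and $\theta'$ in the proof of (13). This gives
$$\|x\|_{\theta'}\le p^{-(\theta'-\theta)\operatorname{bot}_s\Lambda^i_r}\,\|x\|_\theta .$$
By Proposition 6, $\|x\|_\theta\lesssim\|x\|$. Hence $\|\varphi x\|\lesssim p^{-\operatorname{bot}_s\Lambda^i_r}\|x\|$. The spectral radius of $\varphi^a$ on $\bigwedge^sH_0$ is $q^{-\operatorname{bot}_s\Sigma^i}$. Composing over $r$ and letting $\epsilon\to0$ proves (2). ∎

**Proof of Theorem A.** After enlarging the number field, we may assume $U$ is geometrically connected. Choose a smooth projective $X\supset U$ with strict normal crossing boundary such that $f$ extends to a morphism $X\to\mathbb P^1$. Let $P$ be its pole divisor.

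By the degeneration theorem [ESY, §1.2], the numbers $\dim\mathbb H^i(X,\mathcal H^\lambda(0))$ are the irregular Hodge numbers, and their sum over $\lambda$ is $\dim H^i_{\rm dR}(U,d+df)$.

For all but finitely many $\mathfrak p$, the data have good reduction and the multiplicities of $P$ are prime to $p$. The reduction is then clean. Only finitely many $\lambda$ contribute, so by generic base change these dimensions are unchanged for almost all $\mathfrak p$.

Li and Zhang [LZ, Theorem 0.2] prove that $\dim H^i_{\rm rig}(U_{\mathfrak p},\mathcal L_f)=\dim H^i_{\rm dR}(U,d+df)$ for almost all $\mathfrak p$. So the two polygons have the same length. Theorem B(2) gives the inequality. Parts (1) and (2) with $s=\#\Sigma^i$ give equality of the endpoints. ∎
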